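# Gaussian Domination at the Entropic Endpoint of Adjoint Fourier Restriction to Quadratic Surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that for every wave function of finite energy there is a single Gaussian whose free evolution has no larger entropy at any time, for all quadratic dispersion relations at once. Hence Gaussians are the only possible maximizers of the limiting form, as the space exponent tends to 2, of the Strichartz inequality for every quadratic surface, in any dimension and codimension and with any weight in time. The result is a special case of an uncertainty principle for all marginals in phase space. This principle contains the Hirschman–Beckner and Wehrl–Lieb inequalities, and it proves a conjecture of Kechrimparis and Weigert and Holevo's hypothesis of Gaussian maximizers for measurements.

## 1. Introduction

We consider Fourier extension from quadratic surfaces. For a real symmetric $d\times d$ matrix $A$, define $E_A$ by $\widehat{E_Af}(\xi)=e^{-iA\xi\cdot\xi}\hat f(\xi)$. Given such matrices $A_1,\dots,A_\kappa$, let $A(t)=\sum t_jA_j$. The Strichartz estimates for the graph of $\xi\mapsto(A_j\xi\cdot\xi)_j$ take the form
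$$\int_{\mathbb R^\kappa}\|E_{A(t)}f\|_{L^r(\mathbb R^d)}^q\,dt\le C\|f\|_{L^2}^q,\qquad q\Big(\frac12-\frac1r\Big)=\frac{2\kappa}d .\tag{1.1}$$
The paraboloid corresponds to $E_{tI}=e^{it\Delta}$.

The central question is when Gaussians give the best constant. For the paraboloid and $q=r$ they do if $d=1,2$ [10, 16], and Gonçalves and Negro [12] proved that they are local maximizers in every dimension. They are not maximizers for some mixed norms [13], nor for hyperbolic paraboloids with $q=r$ [6].

In this paper we answer the question completely in the limit $r\to2$. For $\|u\|_{L^2}=1$ let
$$h_r(u):=\Big(\frac1r-\frac12\Big)^{-1}\log\|u\|_{L^r},\qquad h(u):=-\int|u|^2\log|u|^2\,dx .$$
The integrand of (1.1) is $\exp(-\frac{2\kappa}d h_r(E_{A(t)}f))$, and $h_r\to h$ as $r\to2$. We prove that Gaussians are optimal for $h$ before any integration in time.

We do **not** prove the conjecture for $q=r$ and $d\ge3$. Remark 4.1 shows that our pointwise statement cannot hold for all data at any fixed $r>2$.

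Throughout, $\Sigma=\Sigma(\mathbb R^d)$ is the space with norm $\|f\|_\Sigma^2=\||x|f\|_{L^2}^2+\|\nabla f\|_{L^2}^2$. A *state* is an $f\in\Sigma$ with $\|f\|_{L^2}=1$. A *Gaussian* is a state that is the exponential of a complex quadratic polynomial, not necessarily isotropic.

### 1.1. Schrödinger equation – Quadratic surfaces

**Theorem 1.1.** *Let $f$ be a state that is not a Gaussian. There are a Gaussian $G$ and $\delta>0$ such that*
$$h(E_Af)\ge h(E_AG)+\delta\qquad\text{for every real symmetric }A .$$

The point is that $G$ does not depend on $A$. The conclusion persists for Lebesgue norms near $L^2$, on bounded sets away from the Gaussians.

**Theorem 1.2.** *Given $M,\eta>0$, there is $r_0=r_0(d,M,\eta)>2$ with the following property. If $f$ is a state with $\|f\|_\Sigma\le M$, at $L^2$-distance at least $\eta$ from the Gaussians, then some Gaussian $G$ satisfies*
$$\|E_Af\|_{L^r}<\|E_AG\|_{L^r}\qquad\text{for all }A\text{ and all }2<r<r_0 .$$

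Integrating Theorem 1.1 gives the limiting form of (1.1), for any surface and any weight.

**Corollary 1.3.** *Let $\mu$ be a Borel measure on the symmetric matrices and let $c>0$. The supremum of $\int e^{-c\,h(E_Af)}d\mu(A)$ over all states equals its supremum over Gaussians. If it is finite and positive, every maximizer is a Gaussian. In particular, every state satisfies*
$$\int_{\mathbb R}e^{-\frac2dh(e^{it\Delta}f)}\,dt\le\frac1{2e},\tag{1.2}$$
$$\int_{\mathrm{Sym}_d}e^{-(d+1)h(E_Af)}\,dA\le(2\pi e)^{-\frac{d(d+1)}2}\int_{\mathrm{Sym}_d}\frac{dB}{\det(I+B^2)^{\frac{d+1}2}} .\tag{1.3}$$
*Equality holds in (1.2) exactly for isotropic Gaussians, and in (1.3) exactly for Gaussians.*

Inequality (1.3) corresponds to the Veronese surface, on which all quadratic monomials appear. We list (1.2) only as an illustration, since it can also be obtained from Beckner's inequality at pairs of times and the planar Blaschke–Santaló inequality. Pairs of times do not suffice for Theorem 1.1, as (1.4) below shows.

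### 1.2. Uncertainty principle – Phase space

Let $D=-i\nabla$. For $v=a+ib\in\mathbb C^n$ put $R_v=a\cdot x+b\cdot D$. A real subspace $L\subset\mathbb C^n$ is *isotropic* if $\operatorname{Im}(\bar v\cdot w)=0$ for all $v,w\in L$, that is, if the operators $R_v$, $v\in L$, commute. It is *Lagrangian* if moreover $\dim L=n$.

Let $v_1,\dots,v_k$ be an orthonormal basis of an isotropic $L$. We denote by $h_L(f)$ the differential entropy of the joint distribution of $R_{v_1},\dots,R_{v_k}$ in the state $f$. It does not depend on the basis.

Let $G_0=\pi^{-n/4}e^{-|x|^2/2}$, in any dimension $n$. Fix $m\ge0$ and let $n=d+m$. For a state $f$ on $\mathbb R^d$ and $L\subset\mathbb C^{n}$, we write $h_L(f)$ for $h_L(f\otimes G_0)$. The $m$ extra variables allow for marginals blurred by Gaussian noise, and for spectrograms with Gaussian windows. The following is our main result.

**Theorem 1.4.** *Let $f$ be a state on $\mathbb R^d$.*

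1. *There is a Gaussian $G$ on $\mathbb R^d$ such that $h_L(f)\ge h_L(G)$ for every isotropic $L\subset\mathbb C^{d+m}$.*
2. *If $f$ is not a Gaussian, there are a Gaussian $G$ and $\delta>0$ such that $h_L(f)\ge h_L(G)+\delta$ for every Lagrangian $L\subset\mathbb C^{d+m}$.*

Thus every lower bound for a positive combination of such entropies can be checked on Gaussians. The constant is explicit under a balancing condition. Write $v'\in\mathbb C^d$ for the first $d$ coordinates of $v$.

**Corollary 1.5.** *Let $\mu$ be a finite Borel measure on the isotropic subspaces with $\int\sum_jv_j'(v_j')^{T}\,d\mu(L)=0$. Then every state satisfies*
$$\int h_L(f)\,d\mu(L)\ge\frac12\log(\pi e)\int\dim L\,d\mu(L).$$
*If $\mu$ gives positive mass to the Lagrangian subspaces, equality forces $f$ to be a Gaussian.*

Two special cases are classical.

- The pair $L=\mathbb R^d,\ i\mathbb R^d$ gives the Hirschman–Beckner inequality [2, 3].
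- For $m=d$, the span of the vectors $(e_j,e_j)$ and $(ie_j,-ie_j)$ gives Lieb's proof of Wehrl's conjecture [21].

For $d=1$, $m=0$ and $N\ge3$ we obtain
$$\frac1N\sum_{j=1}^Nh_{e^{2\pi ij/N}\mathbb R}(f)\ge\frac12\log(\pi e).\tag{1.4}$$
This was conjectured by Kechrimparis and Weigert [19]. For $N=3$, the inequalities for pairs give only $\frac12\log(\pi e\sqrt3/2)$.

Our last result concerns *ensembles*, that is, Borel probability measures $\varpi$ on states with $\int\|f\|_\Sigma^2\,d\varpi<\infty$. Let $I_L(\varpi)$ be the mutual information between $f\sim\varpi$ and the outcome of the measurement $L$. This is the entropy of the averaged outcome distribution minus $\int h_L\,d\varpi$. We call an ensemble *Gaussian* if it consists of the phase space translates of one Gaussian by a normal random vector.

**Corollary 1.6.** *For every ensemble $\varpi$ there is a Gaussian ensemble $\varpi'$, with the same averaged first and second moments of all the $R_v$, such that $I_L(\varpi')\ge I_L(\varpi)$ for every isotropic $L$.*

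This is the hypothesis of Gaussian maximizers for Gaussian measurement channels, formulated by Holevo [14]. The case of one degree of freedom was treated by Holevo and Filippov [15].

The closest earlier result we know for general families of marginals is due to De Palma and Trevisan [7]. They prove Gaussian optimality for bounds on the von Neumann entropy by weighted sums of marginal entropies. For position and momentum their inequality is that of Frank and Lieb [11], with $\log2\pi$ in place of the constant $\log\pi e$ that is sharp for pure states. To our knowledge Theorem 1.4 is new.

The proof deforms $f$ into a random coherent state. The deformation is a Gaussian interpolation in Bargmann space of the type used by Janson [17] for complex hypercontractivity. It can be viewed as a quantum counterpart of Eldan's stochastic localization [8] and of Lehec's entropy formula [20]. The use of Bargmann space for entropy inequalities goes back to Carlen [5]. The choice of $G$ is modelled on John's position [18], as used by Ball [1] for the Brascamp–Lieb inequality.

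## 2. Method of proof

We first describe the argument in general terms. We regard $\mathbb C^n$ as a real Euclidean space. For a symmetric operator $Y$ and a subspace $L$, we write $Y|_L$ for the compression of $Y$ to $L$.

Let $\mathfrak p$ be the space of operators $v\mapsto Z\bar v$, where $Z$ is a complex symmetric $n\times n$ matrix that vanishes outside its upper left $d\times d$ block. These operators are symmetric and anticommute with $i$. The set $\mathcal M=\exp\mathfrak p$ consists of the positive symplectic maps of $\mathbb C^d$, extended by the identity on $\mathbb C^m$. For $\Gamma\in\mathcal M$ put
$$H_\Gamma(L):=\tfrac12\log\det\Gamma|_L .$$
This is the logarithm of the factor by which $\Gamma^{1/2}$ multiplies volumes in $L$. Therefore
$$H_{\Gamma^{1/2}\Gamma_1\Gamma^{1/2}}(L)=H_\Gamma(L)+H_{\Gamma_1}(\Gamma^{1/2}L).\tag{2.1}$$

Let $\mathcal L$ be either the family of all isotropic subspaces or the family of all Lagrangian ones.

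**Theorem 2.1.** *Let $H:\mathcal L\to\mathbb R$ be bounded. Assume that for every $\Gamma\in\mathcal M$ there are $Y_\Gamma\in\mathfrak p$ and $\delta_\Gamma\ge0$ such that*
$$H(L)\ge H_\Gamma(L)+\operatorname{tr}\big(Y_\Gamma|_{\Gamma^{1/2}L}\big)+\delta_\Gamma\qquad\text{for all }L\in\mathcal L .\tag{2.2}$$
*Then there is $\Gamma\in\mathcal M$ such that $H\ge H_\Gamma+\delta_\Gamma$ on $\mathcal L$.*

*Proof.* The function $\phi(\Gamma):=\sup_{\mathcal L}(H_\Gamma-H)$ is finite and continuous on $\mathcal M$. We claim that it tends to infinity at infinity.

Let $\Gamma=e^Y$. Multiplication by $i$ exchanges the eigenspaces of $Y$ with eigenvalues $\lambda$ and $-\lambda$. Hence the eigenspaces with $\lambda>0$, together with a Lagrangian subspace of $\ker Y$, span a Lagrangian $L$. For this $L$ we have $H_\Gamma(L)\ge\frac12\|Y\|$, which proves the claim.

Let $\Gamma$ be a minimizer of $\phi$. For small $\epsilon>0$ put $\Gamma_\epsilon=\Gamma^{1/2}e^{2\epsilon Y_\Gamma}\Gamma^{1/2}\in\mathcal M$. By (2.1) and (2.2), uniformly in $L$,
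$$\begin{aligned}H_{\Gamma_\epsilon}(L)-H(L)&=H_\Gamma(L)-H(L)+\epsilon\operatorname{tr}\big(Y_\Gamma|_{\Gamma^{1/2}L}\big)+O(\epsilon^2)\\&\le(1-\epsilon)\big(H_\Gamma(L)-H(L)\big)-\epsilon\delta_\Gamma+O(\epsilon^2).\end{aligned}$$
Thus $\phi(\Gamma)\le\phi(\Gamma_\epsilon)\le(1-\epsilon)\phi(\Gamma)-\epsilon\delta_\Gamma+O(\epsilon^2)$. Dividing by $\epsilon$ and letting $\epsilon\to0$ gives $\phi(\Gamma)\le-\delta_\Gamma$. $\square$

The hypothesis (2.2) will come from the following linear lower bound, which is the heart of the paper.

**Proposition 2.2.** *To every state $f$ on $\mathbb R^n$ we can associate, in a Borel way, a complex symmetric matrix $Z$ with $\|Z\|\le C_n\|f\|_\Sigma^2$ such that*
$$h_L(f)\ge\frac k2\log(\pi e)+\operatorname{Re}\sum_{j=1}^kZ\bar v_j\cdot\bar v_j\tag{2.3}$$
*for every isotropic $L$ with orthonormal basis $v_1,\dots,v_k$. The inequality is strict if $L$ is Lagrangian and $f$ is not a Gaussian. If $f=f_0\otimes G_0$ with $f_0$ a state on $\mathbb R^d$, then $Z$ vanishes outside its upper left $d\times d$ block.*

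The last term of (2.3) is $\operatorname{tr}(Y|_L)$, where $Yv=Z\bar v$.

## 3. The linear lower bound

### 3.1. The Bargmann transform

We recall some standard facts; see [9, Chapters 1 and 4]. Let $\gamma$ be the standard normal distribution on $\mathbb R^n$, and let $d\gamma_{\mathbb C}=\pi^{-n}e^{-|z|^2}dz$ on $\mathbb C^n$. The Fock space consists of the entire functions in $L^2(\gamma_{\mathbb C})$. We write $\|\cdot\|$ for its norm and $\langle\cdot,\cdot\rangle$ for its scalar product, which is linear in the first slot.

We identify $f\in L^2(\mathbb R^n)$, $U\in L^2(\gamma)$ and $F$ in the Fock space through the unitary maps given, for polynomial $F$, by
$$f(x)=U(\sqrt2\,x)\,G_0(x),\qquad U(y)=\int F(y+i\eta)\,d\gamma(\eta).$$
The operator $a_j=(x_j+iD_j)/\sqrt2$ acts as $\partial_j$ on both $U$ and $F$, and $a_j+a_j^*$ acts on $U$ as multiplication by $y_j$. Put $N=\sum a_j^*a_j$. Then $N=w\cdot\partial_w$ on $F$, and $\|f\|_\Sigma^2=\langle(2N+n)F,F\rangle$.

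For a unitary matrix $g$, let $F^g(w)=F(gw)$, and let $f^g$ be the corresponding function on $\mathbb R^n$. This action is strongly continuous, and it preserves $\|\cdot\|_\Sigma$ and the set of Gaussians.

An orthonormal basis $v_1,\dots,v_k$ of an isotropic $L$ is also orthonormal in the Hermitian sense. So we can choose a unitary $g$ whose first $k$ columns are $\bar v_1,\dots,\bar v_k$. For $j\le k$, the map $F\mapsto F^g$ turns $\bar v_j\cdot a$ into $a_j$, and so it turns $R_{v_j}$ into $x_j$. Hence $h_L(f)$ is the entropy of the marginal of $|f^g|^2$ in the first $k$ variables.

**Lemma 3.1.** *For states with $\|f\|_\Sigma,\|\tilde f\|_\Sigma\le M$ and any isotropic $L$,*
$$|h_L(f)|\le C,\qquad|h_L(f)-h_L(\tilde f)|\le C\|f-\tilde f\|_{L^2},$$
*where $C=C(n,M)$. Moreover $h_L(f)$ is continuous in $L$, and $|h_r(f)-h(f)|\le C|r-2|$ for $r$ in a neighborhood of $2$ that depends only on $n$ and $M$.*

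*Proof.* Let $s$ and $\tilde s$ be the square roots of the two marginals on $\mathbb R^k$. Then $\|s\|_\Sigma,\|\tilde s\|_\Sigma\le M$ and $\|s-\tilde s\|_{L^2}\le\|f-\tilde f\|_{L^2}$. Let $\theta=1/(n+2)$. By the Sobolev and Hölder inequalities, $s$ and $\tilde s$ are bounded in $L^{2+2\theta}\cap L^{2-2\theta}$.

The derivative of $s\mapsto s^2\log s^2$ is $O(s^{1+\theta}+s^{1-\theta})$, so the two bounds follow from the Cauchy–Schwarz inequality. Continuity in $L$ follows from that of $g\mapsto f^g$. Finally, $r\mapsto\int|f|^r$ has a bounded second derivative for $|r-2|\le\theta$, and Taylor's formula gives the last claim. $\square$

Now take $L=\mathbb R^k\times\{0\}$. Until the end of this section, split vectors as $y=(y',y'')$, where $y'$ has $k$ coordinates. Put
$$\rho(y')=\int|U|^2\,d\gamma(y''),\qquad b(y')=\int\nabla U\,\overline U\,d\gamma(y''),\qquad\mathsf m=\int b\,d\gamma=\big(\langle a_jF,F\rangle\big)_{j\le n}.$$
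The law of $y'=\sqrt2x'$ is $\rho\,d\gamma$. Since $y_j^2=1+2a_j^*a_j+a_j^2+a_j^{*2}$, every state satisfies
$$h_L(f)=\frac k2\log(\pi e)+\sum_{j\le k}\Big(\|a_jF\|^2+\operatorname{Re}\langle a_jF,a_j^*F\rangle\Big)-\int\rho\log\rho\,d\gamma .\tag{3.1}$$

### 3.2. Proof of Proposition 2.2

**Step 1: The deformation and the matrix $Z$.** For $0\le t\le1$ and $z\in\mathbb C^n$ let
$$F_{t,z}(w):=F\big(\sqrt t\,w+\sqrt{1-t}\,z\big).$$
If $w$ and $z$ are independent with law $\gamma_{\mathbb C}$, then $\sqrt t\,w+\sqrt{1-t}\,z$ has the same law. Since $a_jF_{t,z}=\sqrt t\,(a_jF)_{t,z}$, it follows that
$$\int_0^1\!\!\int\|a_jF_{t,z}\|^2\,d\gamma_{\mathbb C}(z)\frac{dt}t=\|a_jF\|^2.\tag{3.2}$$
We define
$$Z_{ij}:=\langle a_iF,a_j^*F\rangle-\int_0^1\!\!\int\frac{\mathsf m_i(F_{t,z})\,\mathsf m_j(F_{t,z})}{\|F_{t,z}\|^2}\,d\gamma_{\mathbb C}(z)\frac{dt}t .\tag{3.3}$$
By (3.2) the integral converges absolutely and $\|Z\|\le C_n\|f\|_\Sigma^2$. The matrix $Z$ is symmetric and depends on $f$ in a Borel way. If $F$ does not depend on $w_j$, neither does $F_{t,z}$, and so the $j$-th row and column of $Z$ vanish.

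We have $(F^g)_{t,z}=(F_{t,gz})^g$, and $\gamma_{\mathbb C}$ is invariant under $g$. Hence $Z(F^g)=g^TZ(F)g$. It is therefore enough to prove (2.3) for $L=\mathbb R^k\times\{0\}$, where it reads
$$h_L(f)\ge\frac k2\log(\pi e)+\operatorname{Re}\sum_{j\le k}Z_{jj}.$$

**Step 2: A formula for the entropy.** In this step and the next, $F$ is a polynomial with $\|F\|=1$. Let $\varphi_\epsilon(s)=(s+\epsilon)\log(s+\epsilon)$. On the finite-dimensional space of polynomials $P$ of degree at most $\deg F$, consider
$$\Theta(P):=\int\varphi_\epsilon(\rho_P)\,d\gamma-\varphi_\epsilon(\|P\|^2).$$
This function is smooth, its derivatives grow at most polynomially, and it vanishes on constants. Put $J(t)=\int\Theta(F_{t,z})\,d\gamma_{\mathbb C}(z)$, so that $J(0)=0$ and $J(1)=\Theta(F)$.

For $0<t<1$,
$$\partial_tF_{t,z}=\frac1{2t}NF_{t,z}-\frac{z\cdot\partial_zF_{t,z}}{2(1-t)},\qquad\partial_{z_j}F_{t,z}=\sqrt{\frac{1-t}t}\;a_jF_{t,z}.$$
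The integral against $\gamma_{\mathbb C}$ of the radial derivative of a function equals the integral of half its Laplacian. Since $F_{t,z}$ is holomorphic in $z$, we obtain
$$tJ'(t)=\int(\mathcal A\Theta)(F_{t,z})\,d\gamma_{\mathbb C}(z),$$
where
$$\mathcal A\Theta(P):=\frac12\frac{d}{ds}\Big|_{s=0}\Theta(P+sNP)-\sum_{j=1}^n\partial_\lambda\partial_{\bar\lambda}\Big|_{\lambda=0}\Theta(P+\lambda a_jP).\tag{3.4}$$
By Appendix A,
$$\mathcal A\Theta(P)=\int\frac{|b'|^2-2|\operatorname{Im}b'|^2-|b''|^2}{\rho+\epsilon}\,d\gamma+\frac{|\mathsf m|^2}{\|P\|^2+\epsilon},$$
with $\rho$, $b$ and $\mathsf m$ computed from $P$.

By the Cauchy–Schwarz inequality, this expression is bounded in absolute value by $2\sum_j\|a_jP\|^2$. So (3.2) allows us to integrate in $t$ and let $\epsilon\to0$. The result is
$$\int\rho_F\log\rho_F\,d\gamma=\int_0^1\!\!\int\mathcal R(F_{t,z})\,d\gamma_{\mathbb C}(z)\frac{dt}t,\tag{3.5}$$
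where
$$\mathcal R(P):=\int\frac{|b'|^2-2|\operatorname{Im}b'|^2-|b''|^2}{\rho}\,d\gamma+\frac{|\mathsf m|^2}{\|P\|^2}.$$
Here and below, integrands are taken to be zero where $\rho=0$.

**Step 3: The inequality for polynomials.** The Cauchy–Schwarz inequality, applied first in $y''$ and then in $y'$, gives
$$\int\frac{|b'|^2}\rho\,d\gamma\le\sum_{j\le k}\|a_jP\|^2,\qquad\int\frac{|b''|^2}\rho\,d\gamma\ge\frac{|\mathsf m''|^2}{\|P\|^2}.$$
Expanding the square, we also have
$$\int\frac{|\operatorname{Im}b'|^2}\rho\,d\gamma=\frac{|\operatorname{Im}\mathsf m'|^2}{\|P\|^2}+\mathcal V(P),\qquad\mathcal V(P):=\int\Big|\operatorname{Im}\Big(\frac{b'}\rho-\frac{\mathsf m'}{\|P\|^2}\Big)\Big|^2\rho\,d\gamma .$$
Now $|\mathsf m'|^2-2|\operatorname{Im}\mathsf m'|^2=\operatorname{Re}\sum_{j\le k}\mathsf m_j^2$. Therefore
$$\mathcal R(P)\le\sum_{j\le k}\Big(\|a_jP\|^2+\frac{\operatorname{Re}\mathsf m_j^2}{\|P\|^2}\Big)-2\mathcal V(P).$$
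We insert this in (3.5) and use (3.1), (3.2) and (3.3). The terms $\|a_jF\|^2$ cancel, and we are left with
$$h_L(f)\ge\frac k2\log(\pi e)+\operatorname{Re}\sum_{j\le k}Z_{jj}+2\int_0^1\!\!\int\mathcal V(F_{t,z})\,d\gamma_{\mathbb C}(z)\frac{dt}t .\tag{3.6}$$

**Step 4: General states.** Let $F^{(\ell)}$ be the normalized Taylor polynomials of $F$. They converge to $F$ in $\Sigma$, so their entropies $h_L$ converge by Lemma 3.1.

For fixed $0<t<1$ and $z$, the map $F\mapsto F_{t,z}$ is bounded on the Fock space. Indeed, after a change of variables this amounts to $|\xi-\sqrt{1-t}\,z|^2/t\ge|\xi|^2-C_{t,z}$. Thus the integrands in (3.3) converge pointwise. They are dominated by $\sum_j\|a_jF^{(\ell)}_{t,z}\|^2$, which converges pointwise and, by (3.2), has convergent integrals. Hence $Z(F^{(\ell)})\to Z(F)$. Dropping the last term of (3.6), we obtain (2.3).

For $k=n$ we keep that term. The function $U$ corresponding to $F_{t,z}$ is $y\mapsto W_t(\sqrt t\,y+\sqrt{1-t}\,z)$, where
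$$W_t(\xi):=\int F(\xi+i\sqrt t\,\eta)\,d\gamma(\eta).$$
We have $|F(w)|\le\|F\|e^{|w|^2/2}$. So for $t<1$ the function $W_t$ is entire, and it is the locally uniform limit of the functions $W_t^{(\ell)}$. Since $b/\rho=\nabla U/U$ when $k=n$, Fatou's lemma shows that (3.6) holds for every state in this case.

**Step 5: Strictness.** Suppose that $k=n$ and that equality holds in (2.3). By (3.6), there is $t\in(0,1)$ such that $\mathcal V(F_{t,z})=0$ for almost every $z$. Write $W=W_t$. For those $z$, the function
$$y\mapsto\operatorname{Im}\frac{\nabla W}W\big(\sqrt t\,y+\sqrt{1-t}\,z\big)$$
is constant where it is defined.

Differentiating in $y$ and using continuity, we see that the holomorphic functions $\partial_i(\partial_jW/W)$ are real on the connected open set $\{W\ne0\}$. They are therefore constant, and $W$ is the exponential of a quadratic polynomial.

On the other hand, for polynomials and then by density,
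$$W(\xi)=(2\pi(1-t))^{-n/2}\int U(y)\,e^{-\frac{(\xi-y)\cdot(\xi-y)}{2(1-t)}}\,dy,\qquad\xi\in\mathbb C^n,$$
where $U$ now corresponds to $F$. Take $\xi$ imaginary. It follows that the Fourier transform of the square integrable function $U(y)e^{-|y|^2/(2(1-t))}$ is the exponential of a quadratic polynomial. Then the same is true of $U$, and $f$ is a Gaussian. $\square$

## 4. Proofs of the main results

### 4.1. Proof of Theorem 1.4

Let $\Gamma\in\mathcal M$. The metaplectic representation [9, Chapter 4] provides a unitary operator $T_\Gamma$ on $L^2(\mathbb R^d)$ that preserves $\Sigma$ and the Gaussians and satisfies
$$(T_\Gamma\otimes1)\,R_v\,(T_\Gamma\otimes1)^{-1}=R_{\Gamma^{1/2}v}.$$
A linear change of variables then gives
$$h_L(f)=h_{\Gamma^{1/2}L}(T_\Gamma f)+H_\Gamma(L).\tag{4.1}$$
In particular, the Gaussian $G_\Gamma:=T_\Gamma^{-1}G_0$ has $h_L(G_\Gamma)=\frac12\dim L\,\log(\pi e)+H_\Gamma(L)$.

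Put $H(L):=h_L(f)-\frac12\dim L\,\log(\pi e)$, which is bounded by Lemma 3.1. We apply Proposition 2.2 to $T_\Gamma f\otimes G_0$. Together with (4.1), this gives (2.2) for all isotropic subspaces, with $\delta_\Gamma=0$. Theorem 2.1 yields part (1) with $G=G_\Gamma$.

If $f$ is not a Gaussian, neither is $T_\Gamma f\otimes G_0$. The difference between the two sides of (2.3) is then a positive continuous function on the compact set of Lagrangian subspaces. So (2.2) holds on that set with $\delta_\Gamma>0$, and Theorem 2.1 yields part (2). $\square$

### 4.2. Proof of Theorems 1.1 and 1.2

We have $E_A^{-1}xE_A=x+2AD$. The components of this operator are the $R_v$ with $v=e_j+2iAe_j$, and these vectors span a Lagrangian subspace $L_A$. So $|E_Af|^2$ is the image of $|f^g|^2$ under a linear map, where the map and the unitary matrix $g$ depend only on $A$. Hence
$$h(E_Af)=h_{L_A}(f)+\tfrac12\log\det(I+4A^2),\qquad h_r(E_Af)-h(E_Af)=h_r(f^g)-h(f^g).$$
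The first identity and Theorem 1.4(2), with $m=0$, give Theorem 1.1.

The states in Theorem 1.2 form a compact subset of $L^2$. By Theorem 1.1 and Lemma 3.1, each of them has a relative neighborhood on which one Gaussian $G$ and one $\delta>0$ work. Finitely many such neighborhoods cover the set.

By the second identity and Lemma 3.1, replacing $h$ with $h_r$ changes both sides by $O(r-2)$, uniformly in $A$. So $h_r(E_Af)>h_r(E_AG)$ for $2<r<r_0$. Since $\frac1r-\frac12<0$, this is the desired inequality. $\square$

**Remark 4.1.** The exponent $r_0$ cannot be independent of $M$. Fix $r>2$, let $g_\epsilon=\epsilon^{-d/2}G_0(\cdot/\epsilon)$, and let $f_\epsilon$ be the normalization of $g_\epsilon+E_{-I}g_\epsilon$. As $\epsilon\to0$ we have $\|g_\epsilon\|_{L^r}\to\infty$ and $\|E_{\pm I}g_\epsilon\|_{L^r}\to0$. Thus both $\|f_\epsilon\|_{L^r}$ and $\|E_If_\epsilon\|_{L^r}$ tend to infinity.

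For Gaussians, $h_r-h$ is a constant, and $h(G)+h(E_IG)\ge d\log(2\pi e)$ by the Hirschman–Beckner inequality. So $\|G\|_{L^r}\|E_IG\|_{L^r}$ is bounded, and no Gaussian dominates $f_\epsilon$ at both times.

### 4.3. Proof of Corollary 1.3

The general statement follows at once from Theorem 1.1, so it remains to compute with Gaussians. Up to translations and modulations, $\hat G(\xi)=c\,e^{-(P+iS)\xi\cdot\xi}$, with $P>0$ and $S$ real symmetric. Then $|E_AG|^2$ is the normal density with covariance $P+(S+A)P^{-1}(S+A)$. Therefore
$$e^{-2h(E_AG)}=\frac{(2\pi e)^{-d}\det P}{|\det(S+A+iP)|^2}.$$

The substitution $B=P^{-1/2}(S+A)P^{-1/2}$ has $dA=(\det P)^{(d+1)/2}dB$. It shows that every Gaussian gives equality in (1.3). The integral on the right of (1.3) is finite, as one sees by passing to eigenvalues.

For (1.2), choose an orthonormal basis of $\mathbb C^d$ in which $S+iP$ is triangular, with diagonal entries $\lambda_j$. The numbers $\operatorname{Im}\lambda_j$ are the diagonal entries of $P$ in this basis. By the inequalities of Hadamard and Hölder,
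$$\int e^{-\frac2dh(e^{it\Delta}G)}dt\le\frac1{2\pi e}\int\prod_{j=1}^d\Big(\frac{\operatorname{Im}\lambda_j}{|t+\lambda_j|^2}\Big)^{1/d}dt\le\frac1{2e}.$$
Equality holds exactly when $P$ is diagonal in this basis and all the $\lambda_j$ coincide. This means that $S+iP$ is a multiple of the identity. $\square$

### 4.4. Proof of Corollaries 1.5 and 1.6

For Corollary 1.5, apply Proposition 2.2 to $f\otimes G_0$ and integrate (2.3) against $\mu$. The term containing $Z$ vanishes by the balancing condition. The statement about equality follows from the strictness in Proposition 2.2.

For Corollary 1.6, note that $|h_L(f)|\le C_n\|f\|_\Sigma^2$, by (2.3) and (3.1). The inequality (2.2) is preserved by averaging. So the argument of Section 4.1 applies to $\int h_L\,d\varpi$, and it gives a Gaussian $G$ with
$$\int h_L(f)\,d\varpi(f)\ge h_L(G)\qquad\text{for every isotropic }L .$$

Let $\alpha(v)$ be the variance of $R_v$ under the averaged distribution. We use that normal laws maximize entropy for a given covariance. Taking $L=\mathbb Rv$ with $v\in\mathbb C^d$ a unit vector, we get
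$$\log\operatorname{Var}_G(R_v)\le\int\log\operatorname{Var}_f(R_v)\,d\varpi(f)\le\log\alpha(v).$$
Thus $\alpha-\operatorname{Var}_G$ is a nonnegative quadratic form.

Let $\varpi'$ consist of the translates of $G$ by a normal vector with this covariance, and with the mean that matches the first moments of $\varpi$. For each $L$, the averaged outcome of $\varpi'$ is normal and has the same covariance as that of $\varpi$, so its entropy is at least as large. Translations do not change $h_L$, so $\int h_L\,d\varpi'=h_L(G)\le\int h_L\,d\varpi$. Hence $I_L(\varpi')\ge I_L(\varpi)$. $\square$

## Appendix A. First and second variation of the entropy functional

We compute (3.4) for $\Theta_k(P)=\int\varphi(\rho_P)\,d\gamma(y')$. Here $\varphi=\varphi_\epsilon$, the variable $y'$ has $k$ coordinates, and $U$ corresponds to the polynomial $P$. Since
$$\rho_{P+\lambda a_jP}=\rho+2\operatorname{Re}(\lambda b_j)+|\lambda|^2\int|\partial_jU|^2\,d\gamma(y''),$$
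we have
$$\sum_j\partial_\lambda\partial_{\bar\lambda}\big|_{\lambda=0}\Theta_k(P+\lambda a_jP)=\int\varphi'(\rho)|\nabla U|^2\,d\gamma+\int\varphi''(\rho)|b|^2\,d\gamma .$$

Next, $N=\sum\partial_j^*\partial_j$ on $L^2(\gamma)$. Moreover $\partial_j\rho=2\operatorname{Re}b_j$ for $j\le k$, and $\rho$ does not depend on the other variables. Integrating by parts,
$$\begin{aligned}\frac12\frac d{ds}\Big|_{s=0}\Theta_k(P+sNP)&=\operatorname{Re}\int\varphi'(\rho)\,\overline U\,NU\,d\gamma\\&=\int\varphi'(\rho)|\nabla U|^2\,d\gamma+2\int\varphi''(\rho)|\operatorname{Re}b'|^2\,d\gamma .\end{aligned}$$
Subtracting, we conclude that
$$\mathcal A\Theta_k(P)=\int\varphi''(\rho)\big(|b'|^2-2|\operatorname{Im}b'|^2-|b''|^2\big)\,d\gamma .$$
For $k=0$ we have $\Theta_0(P)=\varphi(\|P\|^2)$ and $\mathcal A\Theta_0(P)=-\varphi''(\|P\|^2)|\mathsf m|^2$. The formula in Step 2 follows, since $\Theta=\Theta_k-\Theta_0$ and $\varphi''(s)=(s+\epsilon)^{-1}$.
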